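# Shellsort in Less Than $n\log^2 n$ Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shellsort can be given increments for which its worst-case running time is $O\bigl(n\log^2 n/(\log\log\log n)^{2/3}\bigr)$. Thus the bound $O(n\log^2 n)$, obtained by V. R. Pratt in 1971, is not optimal. The increments depend on $n$ and do not occur in decreasing order. The proof estimates many passes together, by means of a martingale whose values are distribution functions.

Shellsort [13; 7, §5.2.1] rearranges an array $(X_0,\ldots,X_{n-1})$ in a series of passes. A pass with increment $h$ applies straight insertion to each subarray whose positions form a residue class modulo $h$. It leaves the array *$h$-sorted*, meaning that $X_i\le X_{i+h}$. Any list of positive integers that ends with 1 can serve as the increments. We define the *cost* of a pass to be $n$ plus the number of inversions within its subarrays; this bounds both the comparisons and the exchanges. Let $W(n)$ be the minimum, over all lists of increments, of the total cost on the worst input.

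The average cost has been studied for three passes by Yao [14] and by Janson and Knuth [6]. Its optimal order, with any number of passes, was recently shown to be $n\log n$ by Du and Wan [4] and by Yu [15]. The worst case has been more resistant; see the survey [12]. Pratt [11] used the increments $2^i3^j<n$ to prove that
$$W(n)=O(n\log^2 n),\tag{0.1}$$
and Plaxton, Poonen, and Suel [8, 9, 10] proved, for arbitrary lists of increments, that
$$W(n)=\Omega\bigl(n\log^2 n/(\log\log n)^2\bigr).\tag{0.2}$$
Later constructions such as [5] use fewer passes than Pratt's but take more time, and adding further bases to 2 and 3 does not help [16]. The order of (0.1) has remained the best known. We will show that
$$W(n)=O\left(\frac{n\log^2 n}{(\log\log\log n)^{2/3}}\right).\tag{0.3}$$
The increments can be computed deterministically from $n$ in $n^{o(1)}$ steps, and every pass is an ordinary insertion pass.

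Pratt's argument bounds each pass separately. We will use fewer passes, and for many of them we will bound only the combined cost. The passes are arranged so that larger and larger families of residue classes are merged, one family after another, almost completely. The successive states of the array then nearly form a martingale of distribution functions, run backwards. Such a martingale can keep changing at every step only by concentrating on ever narrower ranges of keys, as a binary search does. The main point is that a small number of preliminary passes suffices to prevent this.

Section 1 bounds the cost of a pass in terms of displacements, and section 2 expresses displacements in terms of threshold functions. Sections 3 and 4 show how to make those functions nearly constant. The martingale inequality is proved in section 5 and applied to arrays in section 6. Section 7 defines the increments, section 8 completes the proof of (0.3), and section 9 describes what remains open.

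Throughout, $\lg$ denotes the binary logarithm, and all constants implied by $O$ are absolute.

## 1. Displacements

We may assume that the keys are $1,2,\ldots,n$ in some order, since breaking ties cannot decrease the cost. We will often use the classical fact that *an $h$-sorted array remains $h$-sorted after any further pass* [7, Theorem 5.2.1K].

Let $\operatorname{pos}(u)$ be the current position of key $u$, and let $\operatorname{pos}_g(u)$ be the position it would have after a pass with increment $g$. Put
$$D_g=\sum_{u=1}^n\bigl|\operatorname{pos}(u)-\operatorname{pos}_g(u)\bigr|.\tag{1.1}$$
The following lemma is a variant of an inequality of Diaconis and Graham [3]. The case $g=1$ is used in [4] and [15].

**Lemma 1.** *If $g$ divides $h$, a pass with increment $h$ does not change $\operatorname{pos}_g$ and does not increase $D_g$. Its cost is at most $n+2D_g/h$.*

**Proof.** Each key stays in its residue class modulo $g$, so $\operatorname{pos}_g$ is unchanged. The pass can be carried out by exchanging inverted pairs. If $x<x'$ and $y<y'$, then $|x-y|+|x'-y'|\le|x-y'|+|x'-y|$; so no such exchange increases $D_g$.

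Now suppose that keys $u>u'$ occupy positions $x<x'$, where $h$ divides $x'-x$. Then $\operatorname{pos}_g(u)>\operatorname{pos}_g(u')$. Hence at least one of $\operatorname{pos}_g(u)-x$ and $x'-\operatorname{pos}_g(u')$ exceeds $(x'-x)/2$, and we charge the inversion to the corresponding key. A key $u$ is charged from one side only, and at most $2|\operatorname{pos}(u)-\operatorname{pos}_g(u)|/h$ times. ∎

When $h$ is much smaller than the average displacement, Pratt's method provides a safe way to reach it.

**Lemma 2.** *Suppose that $g$ divides $h$, that $h\le A$, and that $D_g\le 2nA$. Then the array can be $h$-sorted at cost $O\bigl(n\lg^2(2A/h)\bigr)$, by a list of multiples of $h$ that depends only on $h$ and $A$.*

**Proof.** Use the numbers $h'=2^i3^jh<3A$ in decreasing order; there are $O(\lg^2(2A/h))$ of them. If $h'\ge A$, the pass costs at most $5n$ by Lemma 1. If $h'<A$, the array is already $2h'$-sorted and $3h'$-sorted, hence $mh'$-sorted for every $m\ge2$. In that case the pass costs at most $2n$. ∎

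## 2. Thresholds

From here through section 7 we assume that $M$ divides $n$ and that the array is $M$-sorted. Our goal is to merge its $M$ ordered sublists.

For $0\le r<M$ and for integers $0\le v\le n$, let
$$G_v(r)=r+M\cdot\#\{\,i: i\equiv r\ (\mathrm{mod}\ M),\ X_i\le v\,\}.\tag{2.1}$$
Counts of this kind are also the starting point of [14] and [6]. If we imagine infinite keys beyond the end of the array, $G_v(r)$ is the first position congruent to $r$ whose key exceeds $v$. We regard $r$ as an element of the cyclic group $\mathbb Z_M$, and we extend $G_v$ to all real $v\in[0,n]$ by linear interpolation. Thus $G_v(r)$ is continuous and nondecreasing in $v$, and $G_n(r)=G_0(r)+n$.

In an $h$-sorted array, $X_i>v$ implies $X_{i+h}>v$. Therefore
$$G_v(r+h)\le G_v(r)+h\qquad\text{if the array is $h$-sorted.}\tag{2.2}$$

A subgroup $\Gamma$ of $\mathbb Z_M$ consists of the multiples of some divisor $g$ of $M$. We write $\operatorname{pos}_\Gamma$ and $D_\Gamma$ for $\operatorname{pos}_g$ and $D_g$, and we say that an increment *belongs to* $\Gamma$ if it is a multiple of $g$. Let $G^\Gamma_v(r)$ be the average of $G_v$ over the coset $r+\Gamma$. For integer $v$, averaging (2.1) gives
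$$G_v^\Gamma(r)=(r\bmod g)+\frac{M-g}{2}+g\cdot\#\{\,i:i\equiv r\ (\mathrm{mod}\ g),\ X_i\le v\,\}.\tag{2.3}$$
So merging the sublists of a coset amounts to averaging over it.

For example, let $M=6$ and consider the array
$$(4,1,7,2,3,9,8,5,11,6,10,12).$$
Here $G_5=(6,13,2,9,10,5)$. If $\Gamma=\{0,2,4\}$, so that $g=2$, we get $G_5^\Gamma=(6,9,6,9,6,9)$. The next key, 6, lies in sublist 3. A pass with increment 2 would take it to position $7=G_5^\Gamma(3)-(M-g)/2$.

**Lemma 3.** *If $\Gamma'\subseteq\Gamma$ are subgroups of $\mathbb Z_M$, then*
$$\sum_{u}\bigl|\operatorname{pos}_{\Gamma'}(u)-\operatorname{pos}_\Gamma(u)\bigr|\le nM+\mathrm E\int_0^n\bigl|G_v^{\Gamma'}(r)-G_v^\Gamma(r)\bigr|\,dG_v^\Gamma(r),\tag{2.4}$$
*where the integration is over $v$ and the expectation is over a uniformly random $r\in\mathbb Z_M$.*

**Proof.** Write $\delta_v(r)=G_v^{\Gamma'}(r)-G_v^\Gamma(r)$. Suppose that key $u$ lies in sublist $r$ and that $u-1\le v\le u$. By (2.3),
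$$0\le G_v^\Gamma(r)-\operatorname{pos}_\Gamma(u)\le M,$$
and the same holds for $\Gamma'$. The term for $u$ on the left of (2.4) is therefore at most $M+|\delta_v(r)|$.

The measure $dG_v(r)/M$ gives mass 1 to $[u-1,u]$ when $u$ lies in sublist $r$, and mass 0 otherwise. Hence the left side of (2.4) is at most $nM+\mathrm E\int|\delta_v(r)|\,dG_v(r)$.

We can replace $dG_v$ by $dG_v^{\Gamma'}$, because $\delta_v$ is constant on the cosets of $\Gamma'$. We can then replace $dG_v^{\Gamma'}$ by $dG_v^\Gamma$, because $\delta_0=\delta_n$ implies that $\int|\delta_v|\,d\delta_v=0$. ∎

The *spread* of $\Gamma$ is the largest standard deviation of $G_v$ on a coset of $\Gamma$, taken over all cosets and all $v$. Since $\int_0^n dG_v^\Gamma(r)=n$, the case $\Gamma'=\{0\}$ of Lemma 3 has the following consequence.

**Corollary.** *If the spread of $\Gamma$ is at most $A$, then*
$$D_\Gamma\le n(A+M).\tag{2.5}$$

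We say that $\Gamma$ is *confined to $A$* if its spread is at most $A$ in every $M$-sorted array that is $h$-sorted for all the increments $h$ used so far. This property does not depend on the input. Once established, it holds forever.

## 3. Random generators

Let $\lambda(\Gamma)=\lg|\Gamma|$. A real function $f$ on $\Gamma$ has a Fourier expansion $f=\sum_\chi\hat f(\chi)\chi$, and its variance is the sum of $|\hat f(\chi)|^2$ over the nontrivial characters $\chi$. We need the following version of the theorem of Alon and Roichman [1] on random Cayley graphs.

**Lemma 4.** *Let $c\ge6$, and suppose that every prime factor of $|\Gamma|$ is at least $2^c$. Let $\mathcal X$ be a set of at most $2^\lambda$ nontrivial characters of $\Gamma$, where $\lambda\ge0$. Then there is a multiset $S$ of $\lfloor4\lambda/c\rfloor+1$ elements of $\Gamma$ such that*
$$\sum_{\chi\in\mathcal X}|\hat f(\chi)|^2\le4^c\,\mathrm E\bigl(f(x+s)-f(x)\bigr)^2\tag{3.1}$$
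*for all $f$, where $x\in\Gamma$ and $s\in S$ are uniform and independent.*

**Proof.** Choose $d=\lfloor4\lambda/c\rfloor+1$ elements $s$ independently at random, and let $\delta=2^{-c}$. For $\chi\in\mathcal X$, the value $\chi(s)$ is uniform on the $q$th roots of unity, for some $q\ge1/\delta$. At most $q\delta+1\le2q\delta$ of those roots are at distance less than $2\delta$ from 1. So the probability that $|\chi(s)-1|<2\delta$ for at least half of the chosen elements is at most
$$2^d(2\delta)^{d/2}=2^{-(c-3)d/2}\le2^{-cd/4}<2^{-\lambda}.$$
Consequently some choice of $S$ satisfies
$$\mathrm E_{s\in S}\,|\chi(s)-1|^2\ge4^{-c}\qquad\text{for all }\chi\in\mathcal X.\tag{3.2}$$
By Parseval's identity, the expectation in (3.1) equals $\sum_\chi|\hat f(\chi)|^2\,\mathrm E_{s\in S}|\chi(s)-1|^2$. ∎

When $\mathcal X$ consists of all the nontrivial characters, we take $\lambda=\lambda(\Gamma)$ and call $S$ a *$c$-expander* for $\Gamma$. The left side of (3.1) is then the variance of $f$.

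Given $S$ and a real number $\ell\ge2M$, the *increments of $S$ at length $\ell$* are the integers in the interval $(\ell-M,\ell]$ that are congruent modulo $M$ to $s$ or $-s$ for some $s\in S$. There are at most $2|S|$ of them; they belong to $\Gamma$ and exceed $\ell/2$. After they have all been used, (2.2) tells us that
$$|G_v(r+s)-G_v(r)|\le\ell\qquad\text{for all $v$, all $r$, and all $s\in S$.}\tag{3.3}$$
In particular, *the increments of a $c$-expander at length $\ell$ confine $\Gamma$ to $2^c\ell$.*

The primes dividing $M$ will be large enough for every use that we make of Lemma 4. For now we assume that they are at least 64.

**Corollary.** *If $\Gamma\ne\{0\}$ is confined to $A\ge256M$, it can be confined to $A/2$ at cost $O(n\lambda(\Gamma))$, by increments that belong to $\Gamma$.*

**Proof.** Take the increments of a 6-expander at length $A/128$. By (2.5) and Lemma 2, each can be reached at cost $O(n)$. ∎

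Thus we can halve the spread at cost $O(n\lambda(\Gamma))$. Doing only this would lead back to (0.1). We are going to reduce the average cost of a halving by an unbounded factor.

## 4. Direct sums

Suppose that $\Gamma=\Gamma_1\oplus\cdots\oplus\Gamma_B$ and that each summand has been confined separately. The spread of $\Gamma$ may still be $\sqrt B$ times as large as the spreads of the summands. We could not afford to lose this factor repeatedly, but most of it can be recovered cheaply.

**Lemma 5.** *Let $B\ge2$. Suppose that each $\Gamma_j$ is confined to $\sigma\ge128M$, and that $\lambda(\Gamma_j)\le2\lambda(\Gamma)/B$. Then every sum of some of the $\Gamma_j$ is confined to $\sqrt B\,\sigma$. Furthermore, for any integer $a\ge1$, the group $\Gamma$ can be confined to $2^a\sigma$ at cost*
$$O\bigl(nB\lg B+4^{-a}n\lambda(\Gamma)\bigr),\tag{4.1}$$
*by increments that belong to $\Gamma$.*

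**Proof.** Let $f$ be the restriction of $G_v$ to a coset of $\Gamma$, regarded as a function on $\Gamma$. Let $|\chi|$ be the number of summands on which the character $\chi$ is nontrivial. The sum of $|\hat f(\chi)|^2$ over the characters that are nontrivial on $\Gamma_j$ is the average variance of $f$ on the cosets of $\Gamma_j$. Hence
$$\sum_\chi|\chi|\,|\hat f(\chi)|^2\le B\sigma^2.\tag{4.2}$$
This proves the first assertion for $\Gamma$, and the same argument applies to smaller sums.

Now suppose that $\Gamma$ is confined to $4y\sigma$, where $y\ge1$. Let $\mathcal X$ be the set of characters with $0<|\chi|\le B/y^2$. Such a character is specified by choosing at most $B/y^2$ summands and a character of each, so
$$|\mathcal X|\le2^{B+2\lambda(\Gamma)/y^2}.$$
Apply Lemma 4 to $\mathcal X$ with $c=6$, and reach the resulting increments at length $y\sigma/64$ by means of (2.5) and Lemma 2. This costs $O(nB+n\lambda(\Gamma)/y^2)$.

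Afterwards the characters in $\mathcal X$ contribute at most $y^2\sigma^2$ to the variance, by (3.1) and (3.3). The other characters contribute at most $y^2\sigma^2$, by (4.2). So $\Gamma$ is confined to $2y\sigma$.

Start with the least power of 2 such that $y\ge\max(\sqrt B,2^{a-1})$, and halve $y$ after each step, ending with the step for $y=2^{a-1}$. The costs add up to (4.1). ∎

## 5. A martingale of measures

This section is independent of sorting. Suppose that $x=(x_1,\ldots,x_B)$ is uniformly distributed on a product of finite abelian groups, and that each $x$ determines a finite measure $\mu^x$ on $[0,1]$, without atoms. We write $|\mu|$ for the total mass of a measure $\mu$, and we define
$$\mu_t=\mathrm E(\mu^x\mid x_1,\ldots,x_t),\qquad K_t=\max_{0\le w\le1}\bigl|\mu_{t+1}[0,w]-\mu_t[0,w]\bigr|.\tag{5.1}$$
It is convenient to let $\mu_t=\mu_0$ for $t<0$ and $\mu_t=\mu_B$ for $t>B$.

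If $\mathrm E|\mu^x|^2\le1$, the martingale $\mu_t[0,w]$ makes few large steps for any fixed $w$. Yet every $K_t$ can be large. For instance, if the $x_t$ are bits and $\mu^x$ is the uniform distribution on the numbers whose binary expansion begins with $x$, then $K_t=\frac12$ for $0\le t<B$. The next lemma says that such behavior is impossible when $\mu^x$ varies slowly along the edges of an expander in each coordinate. The expanders may be very weak, provided that $B$ is large.

**Lemma 6.** *Let $1/\varepsilon\ge2$ and $b\ge4^c/\varepsilon^3$ be integers, and let $B=8^b$. Let $S_t$ be a $c$-expander for the $t$th group. Suppose that $\mathrm E|\mu^x|^2\le1$, and that*
$$|\mu^{x'}(I)-\mu^x(I)|\le\varepsilon^2\tag{5.2}$$
*for every interval $I$, whenever $x'$ is obtained from $x$ by adding an element of some $S_t$ to $x_t$. Then*
$$\frac1B\sum_{t=0}^{B-1}\mathrm E\,K_t^2=O(\varepsilon^2).\tag{5.3}$$

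**Proof.** For $0\le t\le B$ let $w_{t,0}=0$ and $w_{t,1/\varepsilon}=1$. For $0<i<1/\varepsilon$, let $w_{t,i}$ be the least $w$ such that $\mu_t[0,w]=i\varepsilon|\mu_t|$. Since distribution functions are monotone,
$$K_t\le\varepsilon|\mu_t|+\max_i\bigl|(\mu_{t+1}-\mu_t)[0,w_{t,i}]\bigr|.\tag{5.4}$$
Let $\mathcal Q_t$ be the partition of $[0,1]$ into intervals by all the points $w_{s,i}$ with $0\le s\le\min(t,B)$. For $t<0$ it has just one cell. The partition $\mathcal Q_t$ is determined by $x_1,\ldots,x_t$; it refines $\mathcal Q_{t-1}$; and it has at most $(B+1)/\varepsilon\le2^{4b}$ cells.

*Choosing a time scale.* We use an energy argument, of the kind familiar from proofs of regularity lemmas. For $s\le t$ let
$$\Phi(s,t)=\mathrm E\sum_{I\in\mathcal Q_s}\mu_t(I)^2,$$
so that $0\le\Phi(s,t)\le1$. If $s\le t\le u$, we have
$$\Phi(s,u)-\Phi(s,t)=\mathrm E\sum_{I\in\mathcal Q_s}\bigl(\mu_u(I)-\mu_t(I)\bigr)^2\tag{5.5}$$
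by the martingale property. We also have
$$\Phi(s,u)-\Phi(t,u)=\mathrm E\sum_{I\in\mathcal Q_s}\ \sum_{J\ne J'}\mu_u(J)\,\mu_u(J'),\tag{5.6}$$
where the inner sum is over ordered pairs of distinct cells of $\mathcal Q_t$ contained in $I$.

Given a positive integer $L$, let $\eta_t$ be the sum of (5.5) and (5.6) when $s=t-L$ and $u=t+L$. Let $\varphi(L)=B^{-1}\sum_{t=0}^{B-1}\Phi(t,t+L)$. Shifting the range of summation by $L$ changes such an average by at most $L/B$, so
$$\frac1B\sum_{t=0}^{B-1}\eta_t\le2\bigl(\varphi(2L)-\varphi(L)\bigr)+\frac{3L}B.$$
The differences $\varphi(2L)-\varphi(L)$ for $L=2^b,2^{b+1},\ldots,2^{2b-1}$ add up to at most 1. Hence one of them is at most $1/b$. We fix that value of $L$; since $3L/B\le1/b$, it satisfies
$$\frac1B\sum_{t=0}^{B-1}\eta_t\le\frac3b.\tag{5.7}$$

*Old division points.* Let $K'_t$ be the maximum of $|(\mu_{t+1}-\mu_t)[0,w']|$ over the division points $w'$ of $\mathcal Q_{t-L}$. We bound it by the dyadic method of Rademacher and Menshov.

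Let $s$ be a multiple of $L$, with $0\le s<B$. When $s\le t<s+L$, all the points $w'$ are division points of $\mathcal Q_s$. For $0\le l\le4b$, form a partition $\mathcal D_l$ by joining the cells of $\mathcal Q_s$ in consecutive groups of $2^l$, starting from the left. Then $[0,w']$ is a disjoint union of at most one cell from each $\mathcal D_l$. Therefore
$$K_t'^{\,2}\le(4b+1)\sum_{l=0}^{4b}\ \sum_{J\in\mathcal D_l}\bigl(\mu_{t+1}(J)-\mu_t(J)\bigr)^2.$$
Now sum over $s\le t<s+L$ and take expectations. The partition $\mathcal D_l$ is known at time $s$, and martingale differences are orthogonal, so each $l$ contributes at most $(4b+1)\,\mathrm E|\mu_{s+L}|^2\le4b+1$. Since $L$ divides $B$ and $L\ge2^b$, we obtain
$$\frac1B\sum_{t=0}^{B-1}\mathrm E\,K_t'^{\,2}\le\frac{(4b+1)^2}{2^b}=O(1/b).\tag{5.8}$$

*New division points.* Fix $t$ and $i$, where $0\le t<B$, and let $w=w_{t,i}$. Let $I=[w',w'']$ be the leftmost cell of $\mathcal Q_{t-L}$ that contains $w$, and put
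$$Y=\mu_{t+L}[w',w],\qquad Y'=\mu_{t+L}[w,w''],\qquad m=\mu_t(I).$$
Notice that $w$, $I$, and $m$ depend only on $x_1,\ldots,x_t$. Let $Z$ be whichever of the numbers $0$ and $m$ is closer to $Y$, taking $0$ in case of a tie, and let $R=|Y-Z|$. Then
$$R\le\min(Y,Y')+|Y+Y'-m|,$$
so that $R^2\le2YY'+2\bigl(\mu_{t+L}(I)-\mu_t(I)\bigr)^2$. Since $w$ is a division point of $\mathcal Q_t$, equations (5.5) and (5.6) give
$$\mathrm E\,R^2\le2\eta_t.\tag{5.9}$$

Thus $Y$ is usually close to $0$ or to $m$. But (5.2) does not let it pass from one value to the other in a single step. To make this precise, fix all coordinates except $x_{t+1}$, and let $\mathrm E'$ and $\operatorname{Var}'$ denote mean and variance with respect to $x_{t+1}$.

If $m<2\varepsilon^2$, then $\operatorname{Var}'Z\le\varepsilon^4$. Suppose instead that $m\ge2\varepsilon^2$, and let $\tilde Y,\tilde Z,\tilde R$ be the new values of $Y,Z,R$ when an element of $S_{t+1}$ is added to $x_{t+1}$. Inequality (5.2) is preserved by averaging over later coordinates, so $|\tilde Y-Y|\le\varepsilon^2\le m/2$. If $\tilde Z\ne Z$, it follows that $m\le R+m/2+\tilde R$. Hence in all cases $|\tilde Z-Z|\le2(R+\tilde R)$. Both $R$ and $\tilde R$ have the same distribution, so (3.1) yields
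$$\operatorname{Var}'Z\le16\cdot4^c\,\mathrm E'R^2.$$

The difference $(\mu_{t+1}-\mu_t)[w',w]$ is the conditional expectation of $Y-\mathrm E'Y$ given $x_1,\ldots,x_{t+1}$. Consequently
$$\begin{aligned}\mathrm E\bigl((\mu_{t+1}-\mu_t)[w',w]\bigr)^2&\le\mathrm E\operatorname{Var}'Y\le2\,\mathrm E\operatorname{Var}'Z+2\,\mathrm E\,R^2\\&\le2\varepsilon^4+68\cdot4^c\eta_t,\end{aligned}\tag{5.10}$$
by (5.9).

*Conclusion.* Split each interval $[0,w_{t,i}]$ in (5.4) at its point $w'$. Bound the square of the maximum of the second parts by the sum of their squares. Then (5.7), (5.8), and (5.10) show that the left side of (5.3) is at most
$$3\varepsilon^2+O(1/b)+3\left(\frac1\varepsilon+1\right)\left(2\varepsilon^4+\frac{204\cdot4^c}{b}\right)=O(\varepsilon^2).\qquad∎$$

## 6. Successive merges

We return to an $M$-sorted array and a subgroup $\Gamma=\Gamma_1\oplus\cdots\oplus\Gamma_B$. Let $\Sigma_j=\Gamma_1\oplus\cdots\oplus\Gamma_j$, with $\Sigma_0=\{0\}$. Imagine that we merge the sublists in each coset of $\Sigma_1$, then those in each coset of $\Sigma_2$, and so on. In the $j$th merge the keys travel a total distance of
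$$T_j=\sum_u\bigl|\operatorname{pos}_{\Sigma_{j-1}}(u)-\operatorname{pos}_{\Sigma_j}(u)\bigr|.\tag{6.1}$$

**Lemma 7.** *Let $\varepsilon$, $c$, and $B$ be as in Lemma 6. Suppose that the spread of $\Gamma$ is at most $A$, where $2M/\varepsilon^2\le A\le n$. Suppose also that, for each $j$, the array has been sorted by the increments of a $c$-expander for $\Gamma_j$ at length $\varepsilon^2A$. Then*
$$T_1+\cdots+T_B=O(\varepsilon BnA).\tag{6.2}$$

**Proof.** The terms $nM$ in Lemma 3 contribute at most $\varepsilon BnA$ altogether. So it suffices to prove that
$$\sum_{j=1}^B\mathrm E\int_0^n\bigl|G_v^{\Sigma_{j-1}}(r)-G_v^{\Sigma_j}(r)\bigr|\,dG_v^{\Sigma_j}(r)=O(\varepsilon BnA)\tag{6.3}$$
when $r$ is uniform on a fixed coset $r_0+\Gamma$.

Number the coordinates backwards, writing $r=r_0+x_1+\cdots+x_B$ with $x_t\in\Gamma_{B+1-t}$. Then
$$G_v^{\Sigma_j}(r)=\mathrm E\bigl(G_v(r)\mid x_1,\ldots,x_t\bigr),\qquad t=B-j.$$
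The mean $\mathrm E\,G_v(r)$ rises continuously by $n$ as $v$ goes from 0 to $n$. Hence we can cut $[0,n]$ into $\lceil n/A\rceil\le2n/A$ intervals, on each of which it rises by at most $A$. Let $[\alpha,\beta]$ be one of them, and define a measure on it by
$$\mu^x[\alpha,v]=\frac{G_v(r)-G_\alpha(r)}{3A}.$$
This measure has no atoms. We have $\mathrm E|\mu^x|^2\le1$, because $G_\alpha$ and $G_\beta$ have standard deviations at most $A$ and their means differ by at most $A$. Condition (5.2) follows from (3.3). So Lemma 6 applies, with $[\alpha,\beta]$ in place of $[0,1]$.

Let $d_t=G_\alpha^{\Sigma_{j-1}}(r)-G_\alpha^{\Sigma_j}(r)$, where again $t=B-j$. These are the differences of a single martingale, so $\sum_t\mathrm E\,d_t^2\le A^2$. The part of the $j$th integral in (6.3) that comes from $[\alpha,\beta]$ is at most
$$\bigl(|d_t|+3AK_t\bigr)\cdot3A|\mu_t|.$$
By the Cauchy–Schwarz inequality and (5.3), the expectations of these quantities add up to at most
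$$3A^2\sqrt B+O(\varepsilon BA^2)=O(\varepsilon BA^2).$$
Multiplication by the number of intervals gives (6.3). ∎

## 7. The increments

Everything now depends on one integer parameter $a\ge6$. We set
$$\varepsilon=8^{-a},\quad c=a^3,\quad b=4^c/\varepsilon^3,\quad B=8^b,\quad k=ab,\quad N=B^k.\tag{7.1}$$
Let $M$ be the product of the $N$ smallest primes that exceed $N$. By Chebyshev's estimates, these primes are less than $N^2$.

Place the primes at the leaves of a complete $B$-ary tree of height $k$. We identify each node with the subgroup of $\mathbb Z_M$ whose order is the product of the primes at or below that node. The root is $\mathbb Z_M$, and every internal node $\Gamma$ is the direct sum of its children $\Gamma_1,\ldots,\Gamma_B$. The logarithms of the primes lie between $\lg N$ and $2\lg N$, where $\lg N=k\lg B\ge c$. Therefore
$$c\le\lambda(\Gamma_j)\le2\lambda(\Gamma)/B,\qquad B\lg B\le\lambda(\Gamma)/a.\tag{7.2}$$
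All the primes exceed $2^c$, so Lemma 4 is available with each of the parameters $6$, $a$, and $c$.

**Lemma 8.** *There is an absolute constant $C$ with the following property. Suppose that a node $\Gamma$ of height $i$ is confined to $A$, where*
$$128\cdot4^{ai}BM\le A\le n.\tag{7.3}$$
*Then $\Gamma$ can be confined to $A/(2^{ai}B)$ by increments that belong to $\Gamma$ and depend only on $\Gamma$ and $A$. Their total cost, on every input, is at most*
$$C\,(b+i/a)\,n\lambda(\Gamma).\tag{7.4}$$

**Proof.** If $i=0$, we apply the corollary to Lemma 4 exactly $\lg B=3b$ times. Condition (7.3) guarantees that the bound being halved is always at least $256M$.

If $i>0$, let $\Gamma_1,\ldots,\Gamma_B$ be the children of $\Gamma$. We proceed as follows.

1. For each $j$, take the increments of a $c$-expander for $\Gamma_j$ at length $\varepsilon^2A$, and reach each of them by the method of Lemma 2.
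2. For $j=1,2,\ldots,B$ in turn, do both of these things:
   - (a) Make one pass with each increment of an $a$-expander for $\Gamma_j$ at length $\varepsilon A$. This confines $\Gamma_j$ to $2^a\varepsilon A=4^{-a}A$.
   - (b) Apply the present lemma to $\Gamma_j$ and $4^{-a}A$. This confines $\Gamma_j$ to $\sigma=A/(2^{a(i+1)}B)$.
3. Apply Lemma 5, confining $\Gamma$ to $2^a\sigma=A/(2^{ai}B)$.

These operations are legitimate. The lengths in steps 1 and 2(a) are at least $A/B\ge128M$; the number $4^{-a}A$ satisfies (7.3) for height $i-1$; and $\sigma\ge128M$.

In step 1 there are $O(\lambda(\Gamma)/c)$ increments to be reached, by (7.2). We have $D_\Gamma\le2nA$ throughout, by (2.5), so each of them costs $O(n\lg^2(4/\varepsilon^2))=O(na^2)$. Since $c=a^3$, step 1 costs $O(n\lambda(\Gamma)/a)$. Step 3 also costs $O(n\lambda(\Gamma)/a)$, by (4.1) and (7.2).

The crucial step is 2(a). Define $T_1,\ldots,T_B$ by (6.1), for the array as it stands at the end of step 1. These numbers satisfy (6.2).

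Consider the moment when step 2(a) begins for a given $j$. All increments used since step 1 belong to $\Sigma_{j-1}$. Hence $\operatorname{pos}_{\Sigma_{j-1}}$ and $\operatorname{pos}_{\Sigma_j}$ have not changed, by Lemma 1. Moreover, $\Gamma_1,\ldots,\Gamma_{j-1}$ have been confined to $\sigma$, so the argument of (4.2) shows that $\Sigma_{j-1}$ is confined to $\sqrt B\,\sigma\le A/\sqrt B\le\varepsilon A$. The triangle inequality and (2.5) now give
$$D_{\Sigma_j}\le D_{\Sigma_{j-1}}+T_j\le2\varepsilon nA+T_j.\tag{7.5}$$

The increments about to be used belong to $\Sigma_j$ and exceed $\varepsilon A/2$. By Lemma 1 and (7.5), each of their passes costs at most $9n+4T_j/(\varepsilon A)$. By (7.2), there are $O(\lambda(\Gamma)/(aB))$ such passes. The total cost of step 2(a), over all $j$, is therefore
$$O\left(\frac{\lambda(\Gamma)}{aB}\right)\left(9nB+\frac{4(T_1+\cdots+T_B)}{\varepsilon A}\right)=O\left(\frac{n\lambda(\Gamma)}a\right).$$

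Finally, step 2(b) costs at most $C(b+(i-1)/a)\,n\lambda(\Gamma)$ in all, by induction, because $\sum_j\lambda(\Gamma_j)=\lambda(\Gamma)$. The constants in our estimates for the other steps do not involve $C$. So (7.4) holds if $C$ is large enough. ∎

At the root, where $i=k=ab$, Lemma 8 achieves at least $a^2b$ halvings at cost $O(bn\lg M)$. We have gained a factor of order $a^2$ over the method of section 3.

## 8. The complete sort

**Theorem 1.** *Let $M$ be defined from $a$ as in section 7, and let $n$ be a multiple of $M$. There is a list of increments that sorts every $M$-sorted array of length $n$ at cost*
$$O\left(\frac{n\lg n\,\lg M}{a^2}+n\lg^2M\right).\tag{8.1}$$

**Proof.** Since $0\le G_v(r)<2n$, the group $\mathbb Z_M$ is confined to $A=n$ from the start. Apply Lemma 8 at the root repeatedly, as long as $A\ge M^2$. Condition (7.3) holds because $M>N^N\ge128\cdot4^{ak}B$.

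There are at most $1+(\lg n)/(a^2b)$ applications, each of cost $O(bn\lg M)$, and $b\le\lg M$. At the end we have $D_1\le2nM^2$, by (2.5). Lemma 2 with $h=g=1$ and $A=M^2$ finishes the sort at cost $O(n\lg^2M)$. ∎

**Theorem 2.** *For all sufficiently large $n$ there are increments with which shellsort sorts every array of $n$ keys at cost*
$$O\left(\frac{n\log^2n}{(\log\log\log n)^{2/3}}\right).$$
*They can be computed deterministically in $n^{o(1)}$ steps.*

**Proof.** By (7.1) we have $\lg N=3ab^2=3a\cdot2^{4a^3+18a}$. Also $N\lg N\le\lg M\le2N\lg N$. Hence $\lg\lg\lg M=\Theta(a^3)$. Choose the largest $a$ for which $\lg M\le(\lg n)^{1/3}$; then
$$a=\Theta\bigl((\log\log\log n)^{1/3}\bigr).\tag{8.2}$$

Let $M^J$ be the largest power of $M$ that does not exceed $n$. We may assume that $M^J$ divides $n$ and that $n\le M^{J+1}$. Indeed, we can imagine fewer than $n$ large keys appended to the array in increasing order; they never move and are never inverted.

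First we $M^J$-sort the array, using Lemma 2 with $h=g=M^J$ and $A=n$. This costs $O(n\lg^2M)$.

Next we consider $i=J-1,\ldots,1,0$ in turn. When the array is $M^{i+1}$-sorted, each residue class modulo $M^i$ is an $M$-sorted array of length $n/M^i$. Take the increments of Theorem 1 for that length, and multiply them by $M^i$. They sort all the classes simultaneously, and the costs for the classes add up to at most (8.1).

Since $J\le\lg n/\lg M$, the total cost is
$$O\left(\frac{n\lg^2n}{a^2}+n\lg n\,\lg M\right).$$
The second term is $O(n\lg^{4/3}n)$, and the first has the stated order by (8.2).

Each multiset that we have taken from Lemma 4 has $O(\lg M)$ elements. One that satisfies (3.2) can be found by exhaustive search in $M^{O(\lg M)}=n^{o(1)}$ steps. Altogether there are $O(\log^2n)$ increments, so the whole list can be computed in $n^{o(1)}$ steps. ∎

## 9. How much further?

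Theorem 2 shows that $W(n)=o(n\log^2n)$, but it does not close the gap between the upper bound and (0.2). It also has no practical value, since $M$ is enormous even when $a=6$.

The triple logarithm comes from Lemma 6, where the choice of a time scale forced $\lg B$ to be as large as $4^c/\varepsilon^3$. Suppose that lemma could be proved whenever $\lg B$ exceeds a fixed polynomial in $c$ and $\lg(1/\varepsilon)$. The same construction would then give $W(n)=O\bigl(n\log^2n/(\log\log n)^\delta\bigr)$ for some $\delta>0$, an upper bound of the same form as (0.2).

The order of the passes is essential to our argument. Step 2(b) descends to short increments, in order to finish one merge, before step 2(a) returns to long increments and begins the next; this is what justifies (7.5). The lower bound (0.2) allows increments in any order, as we have done. But shellsort is traditionally run with decreasing increments, and for the related sorting networks Cypher [2] proved the lower bound $\Omega(n\log^2n/\log\log n)$ under that restriction. Whether decreasing increments can achieve worst-case time $o(n\log^2n)$ remains open.
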